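\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Emb}{\operatorname{Emb}}

\title[Finiteness of Liouville fillings in $\R^4$]
{Hypersurfaces of restricted contact type in $\R^4$\\ have finitely many Liouville fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a contact $3$--manifold with a Liouville cobordism to the standard
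$3$--sphere has only finitely many Liouville fillings, up to diffeomorphism
relative to the boundary and Liouville homotopy. This applies to every
hypersurface of restricted contact type in $\R^4$, in particular to every
rational homology sphere of contact type, and to the boundary of every strictly
pseudoconvex polynomially convex domain in $\C^2$. The proof compares the
holomorphic fibrations belonging to two different fillings. We also show that
the result is sharp in two directions. There is a hyperbolic rational homology
sphere of contact type in $\CP^2$ with infinitely many pairwise non-homeomorphic
rational homology ball Stein fillings, all of which embed symplectically in
$\CP^2$. There is also a hypersurface of contact type in $\R^4$, with $b_1=1$,
which has infinitely many pairwise non-homeomorphic Stein fillings, all of which
embed symplectically in $\R^4$.
\end{abstract}

\maketitle

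\section{Introduction}

A \emph{Liouville form} on a compact $4$--manifold $W$ is a $1$--form $\lambda$
such that $d\lambda$ is symplectic and the vector field dual to $\lambda$ points
outward along $\partial W$. A \emph{Liouville filling} of a closed, connected,
cooriented contact $3$--manifold $(Y,\xi)$ is such a pair $(W,\lambda)$ together
with an identification of $(\partial W,\ker\lambda)$ with $(Y,\xi)$. Stein
fillings are the main examples. We call two Liouville fillings \emph{equivalent}
if there is a diffeomorphism $\Psi\colon W\to W'$, equal to the identity on $Y$,
such that $\lambda$ and $\Psi^*\lambda'$ are joined by a path of Liouville forms.
Equivalent fillings have exact symplectomorphic completions
\cite[Proposition~11.8]{CE}.

A basic problem is to decide which contact $3$--manifolds have finitely many
fillings. Finiteness up to diffeomorphism has mostly been obtained through
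explicit classifications, as for the sphere \cite{Gromov,McDuff}, lens spaces
\cite{Lisca} and the $3$--torus \cite{Wendl}. For wider classes, such as planar
contact manifolds and those with a uniruled cap, there are bounds on the Betti
numbers of fillings, and hence finitely many homeomorphism types of simply
connected fillings \cite{Kaloti,LMY,LW}. Such bounds do not imply finiteness.
The first infinite families of Stein fillings are due to Ozbagci and Stipsicz
\cite{OS}. Baykur \cite{Baykur} found one with planar boundary, and Ozbagci
\cite{Oz1,Oz2} showed that the members of such a family can even be rational
homology balls. So planarity does not force finiteness, even among the fillings
with the smallest possible Betti numbers.

\smallskip
\noindent\emph{Finiteness.} Our main result gives a geometric condition which
does force it.

\begin{theorem}\label{thm:finite}
Suppose that there is a Liouville cobordism with negative end $(Y,\xi)$ and
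positive end $(S^3,\xi_{\mathrm{st}})$. Then $(Y,\xi)$ has only finitely many
Liouville fillings up to equivalence. In particular, it has only finitely many
Stein fillings up to diffeomorphism.
\end{theorem}

A closed connected hypersurface $Y$ in a symplectic $4$--manifold is of
\emph{contact type} if a primitive of the symplectic form, defined near $Y$,
restricts to a contact form on $Y$. It is of \emph{restricted contact type} if
the primitive can be defined on the whole manifold.

\begin{corollary}\label{cor:finite}
Each of the following contact $3$--manifolds $(Y,\xi)$ has only finitely many
Liouville fillings up to equivalence:
\begin{enumerate}
\item a hypersurface of restricted contact type in the standard symplectic $\R^4$;
\item a rational homology sphere of contact type in $\R^4$;
\item the boundary of a compact, connected, strictly pseudoconvex and
polynomially convex domain in $\C^2$;
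\item the result of contact $(+1)$--surgery on a Legendrian link in
$(S^3,\xi_{\mathrm{st}})$.
\end{enumerate}
Moreover, if $W$ is a Liouville filling of one of them, the contactomorphisms of
$(Y,\xi)$ which extend to diffeomorphisms of $W$ form a subgroup of finite index.
\end{corollary}

No assumption is made on the open books of $(Y,\xi)$ or on the fundamental groups
of the fillings, and the theorem excludes infinite exotic families as well as
families distinguished by topology. Case~(2) includes hyperbolic homology spheres
(Remark~\ref{rem:ball}). The smooth analogue is false: a fixed homology sphere can
bound infinitely many pairwise non-diffeomorphic contractible domains in $S^4$
\cite{AAPY}. Finiteness also cannot be improved to uniqueness, or to a bound
independent of $(Y,\xi)$ (Remark~\ref{rem:many}).

\smallskip
\noindent\emph{Sharpness.} In case~(2) one cannot replace $\R^4$ by $\CP^2$, and
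in case~(1) one cannot drop the word ``restricted''. We state this for Weinstein
fillings, which are Stein after a homotopy \cite[Theorem~1.1]{CE}.

\begin{theorem}\label{thm:infinite}
\leavevmode
\begin{enumerate}
\item There is a hyperbolic contact rational homology sphere with infinitely many
pairwise non-homeomorphic Weinstein fillings, all of which embed symplectically
in $\CP^2$. They are rational homology balls with first homology $\Z/6$, and
they are all homotopy equivalent.
\item There is a hyperbolic contact $3$--manifold with first homology $\Z$ which
has infinitely many pairwise non-homeomorphic Weinstein fillings, all of which
embed symplectically in $\R^4$. They are all homotopy equivalent to the
complement of the trefoil.
\end{enumerate}
\end{theorem}

Part~(1) shows that the phenomenon discovered in \cite{Oz1} occurs inside $\CP^2$,
and within a single homotopy type. The rational homology balls obtained in
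\cite{Oz2} from the disk cotangent bundle of the Klein bottle cannot be used for
this, because $\CP^2$ contains no Lagrangian Klein bottle \cite{Shev}.

\smallskip
\noindent\emph{The proofs.} The cobordism in Theorem~\ref{thm:finite} gives a cap
$C$ which closes up every filling to $S^2\times S^2$. By work of Gromov and
McDuff, each of these closed manifolds has a vertical and a horizontal fibration
by holomorphic spheres. We use the same almost complex structure on $C$ for all
fillings. The key step is that any infinite sequence of fillings contains two
members such that the vertical fibration of one and the horizontal fibration of
the other together embed $C$ in $S^2\times S^2$. The complement of this embedding
shares a fibration with each of the two fillings. Smale's theorem on
diffeomorphisms of the disk then identifies it with both.

For Theorem~\ref{thm:infinite} we follow the scheme of \cite{Oz2}: we attach
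handles to a fixed Stein domain after applying the powers of a torus twist of its
boundary. Our domain is the complement of a cuspidal plane curve. Related twists
were used in \cite{ADK} to explain Moishezon's non-isotopic symplectic curves. The
handles form a homotopically trivial cobordism which destroys the symmetry of the
boundary, an idea of Akbulut and Ruberman \cite{AR} in the smooth category. To fit
this cobordism inside the original domain we use an approximation theorem of
Dimitroglou Rizell \cite{DR}, in the spirit of the reversed concordances of
\cite{DRG}.

The proof of Theorem~\ref{thm:finite} is by compactness and gives no explicit
bound. We do not know whether a homology sphere of contact type in $\R^4$ can have
two inequivalent fillings, or whether finiteness holds for \emph{integral}
homology spheres of contact type in $\CP^2$.

\smallskip
\noindent\emph{Outline.} Section~\ref{sec:fibrations} contains the holomorphic
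curve arguments. In Section~\ref{sec:finite} we deduce Theorem~\ref{thm:finite}
and Corollary~\ref{cor:finite}. Section~\ref{sec:infinite}, which is independent
of the two preceding sections, proves Theorem~\ref{thm:infinite}.

\section{Fibrations by holomorphic spheres}\label{sec:fibrations}

In this section and the next, $(V,\lambda)$ is a Liouville cobordism from
$(Y,\xi)$ to $(S^3,\xi_{\mathrm{st}})$, and $\alpha=\lambda|_Y$.

\subsection{The cap}

After adding a piece of the symplectization to $V$, we may assume that its
positive end is a round sphere in $\C^2$ with the standard contact form. Glue to
this end the complement of the round ball in a large open polydisk $D\times D$,
and compactify each factor $D$ to a sphere by adding a point $\infty$. The result
is a compact symplectic manifold $(C,\omega)$ with concave boundary $Y$. It
contains the spheres
\[
A=S^2\times\{\infty\},\qquad B=\{\infty\}\times S^2,
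\]
which satisfy $A\cdot A=B\cdot B=0$ and $A\cdot B=1$. The form $\lambda$ extends
to a primitive of $\omega$ on $C\setminus(A\cup B)$. For $t<0$ put
\[
C_t=([t,0]\times Y)\cup C,\qquad Y_t=\partial C_t ,
\]
where $\lambda=e^s\alpha$ on the collar and $s$ is its first coordinate.

We fix once and for all a compatible almost complex structure $J$ on $C_{-4}$. We
take it to be the product structure near $A\cup B$ and cylindrical on
$[-4,0]\times Y$. The latter means that $J$ is independent of $s$, preserves $\xi$
and sends $\partial_s$ to the Reeb field of $\alpha$. Thus $\alpha\circ J=ds$ on
the collar.

Let $W$ be a Liouville filling of $(Y,\xi)$. After rescaling and adding a piece of
the symplectization, which does not change its equivalence class, its Liouville
form restricts to $\alpha$ on $Y$. We always assume this. The negative Liouville
flow embeds $(-\infty,0]\times Y$ in $W$, so the closed symplectic manifold
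$M=W\cup C$ contains $C_{-4}$. We extend $J$ arbitrarily to a compatible almost
complex structure on $M$.

\begin{lemma}[Gromov, McDuff]\label{lem:GM}
There is a diffeomorphism $(\pi,\rho)\colon M\to S^2\times S^2$, equal to the
identity on $A\cup B$, such that the fibers of $\pi$ and of $\rho$ are embedded
holomorphic spheres in the classes of $B$ and of $A$, respectively.
\end{lemma}

\begin{proof}
The symplectic form is exact on $M\setminus(A\cup B)$, so every nonconstant
holomorphic sphere meets $A\cup B$. By positivity of intersections its
intersection number with $A+B$ is at least one. Since $A$ and $B$ both have
intersection number one with $A+B$, spheres in these classes are simple and cannot
bubble. The standard argument, using the adjunction formula and automatic
transversality, now shows that each of the two classes gives a smooth fibration of
$M$ by embedded holomorphic spheres, see \cite{Gromov,McDuff} and
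\cite[\S9.4]{MS}. Two fibers from different fibrations meet once and transversely.
Let $\pi(x)$ be the point where the sphere of class $B$ through $x$ meets $A$, and
define $\rho$ symmetrically.
\end{proof}

We call the fibers of $\pi$ \emph{vertical} and the fibers of $\rho$
\emph{horizontal}. The isomorphism $TM/\ker d\pi\to TS^2$ induced by $d\pi$
preserves the complex orientations along $A$, and therefore everywhere. The same
holds for $\rho$.

The next lemma is the only place where the convexity of the collar enters the
holomorphic curve argument. It is an instance of the integrated maximum principle
of \cite{AS}. By a \emph{holomorphic cycle} in an open manifold we mean a locally
finite sum, with positive integer coefficients, of irreducible curves. An
irreducible curve is the image of a connected Riemann surface under a proper,
nonconstant, generically injective holomorphic map.

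\begin{lemma}\label{lem:connected}
\leavevmode
\begin{enumerate}
\item Every irreducible curve in $\Int C_{-3}$ meets $A\cup B$.
\item For $-4<t<0$, every vertical or horizontal sphere meets $C_t$ in a nonempty
connected set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a compact connected Riemann surface, and let
$u\colon S\to C_t\setminus(A\cup B)$ be holomorphic with
$u(\partial S)\subset Y_t$. If $\nu$ is an outward normal along $\partial S$, then
$i\nu$ is positively tangent to $\partial S$, and
\[
u^*\lambda(i\nu)=e^t\,\alpha(J\,du(\nu))=e^t\,ds(du(\nu))\le0 .
\]
By Stokes' theorem $\int_Su^*\omega\le0$, so $u$ is constant.

For (1), apply this to a component of the preimage of $C_t$, where $t$ is a
regular level slightly above $-3$. For (2), let $L$ be the sphere. If $L$ is
transverse to $Y_t$, then every component of $L\cap C_t$ meets $A\cup B$. The set
$L\cap(A\cup B)$ is a point or one of the spheres $A$ and $B$, so there is exactly
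one component. For arbitrary $t$, the set $L\cap C_t$ is a nested intersection of
compact connected sets $L\cap C_{t'}$, with regular levels $t'$ increasing to $t$.
\end{proof}

\subsection{Mixing the fibrations of two fillings}

Let $W_1,W_2,\ldots$ be a sequence of Liouville fillings of $(Y,\xi)$. Write
$M_n=W_n\cup C$, and let $(\pi_n,\rho_n)$ be the diffeomorphism of
Lemma~\ref{lem:GM}. All these maps are defined on $C_{-4}$, and there all their
fibers are holomorphic for the same $J$.

\begin{proposition}\label{prop:mix}
After passing to a subsequence, the map
\[
(\pi_m,\rho_n)\colon\Int C_{-1}\longrightarrow S^2\times S^2
\]
is an open embedding for all sufficiently large $m$ and $n$.
\end{proposition}

We have no control over the almost complex structures inside the fillings, so we
use Gromov compactness in the following local form
\cite[Proposition~3.3]{Taubes}. A sequence of holomorphic cycles in $\Int C_{-4}$
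with bounded area has a subsequence whose restrictions to $\Int C_{-3}$ converge
to a holomorphic cycle. The convergence holds both as currents and, on compact
subsets, as point sets.

\begin{proof}
Let $\mathcal K$ be the space of nonempty compact subsets of $C_{-4}$ with the
Hausdorff metric. Let $\mathcal V_n\subset\mathcal K$ be the closure of the set of
all $L\cap C_{-4}$, where $L$ is a vertical sphere of $M_n$. The space
$\mathcal K$ is compact, and so is the space of its nonempty compact subsets. We
pass to a subsequence for which $\mathcal V_n$ converges.

Suppose that the conclusion fails for pairs $(m_k,n_k)$ with $m_k,n_k\to\infty$.
Then $(\pi_{m_k},\rho_{n_k})$ is not injective or is not an immersion. Two complex
lines in a tangent space are transverse or equal. Hence there are a vertical sphere
$L_k\subset M_{m_k}$ and a horizontal sphere $H_k\subset M_{n_k}$ which have two
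common points, or a point of tangency, in $\Int C_{-1}$. By the choice of the
subsequence there are vertical spheres $L'_k\subset M_{n_k}$ such that the
Hausdorff distance between $L_k\cap C_{-4}$ and $L'_k\cap C_{-4}$ tends to zero.

All these spheres have area $\omega(A)=\omega(B)$. So we may assume that $L_k$,
$L'_k$ and $H_k$ converge in $\Int C_{-3}$ to holomorphic cycles $L$, $L'$ and
$H$. The cycles $L$ and $L'$ have the same support. Integrating Thom forms of $A$
and $B$, we obtain
\[
L\cdot A=L'\cdot A=H\cdot B=1,\qquad L\cdot B=L'\cdot B=H\cdot A=0 .
\]
By Lemma~\ref{lem:connected}(1) and positivity of intersections, every irreducible
curve in $\Int C_{-3}$ has intersection number at least one with $A+B$. This
includes $A$ and $B$ themselves. Therefore each of $L$, $L'$ and $H$ is a single
irreducible curve with multiplicity one. It follows that $L=L'$ as currents. It
also follows that $L$ and $H$ are distinct irreducible curves, so $L\cap H$ is
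discrete.

Choose $t\in(-2,-1)$ such that $Y_t$ misses $L\cap H$ and is transverse to all the
spheres $L_k$, $L'_k$ and $H_k$. Choose disjoint compact submanifolds
$E,F\subset Y_t$ of codimension zero, possibly empty, whose interiors contain
$L\cap Y_t$ and $H\cap Y_t$, respectively. For large $k$, the parts of our spheres
lying in $C_t$ define classes
\[
[L_k],\,[L'_k]\in H_2(C_t,E;\Z),\qquad [H_k]\in H_2(C_t,F;\Z).
\]

We claim that $[L_k]-[L'_k]$ is a torsion class for large $k$. Every class in
$H^2(C_t,E;\R)$ is represented by a closed form $\eta$ which vanishes near $E$.
The compact set $Y_t\cap\operatorname{supp}\eta$ is disjoint from $L$, so it has a
neighborhood which misses $L_k$ and $L'_k$ for all large $k$. Cutting $\eta$ off
in that neighborhood and extending it by zero gives a compactly supported form on
$\Int C_{-3}$, with the same integrals over $L_k$ and $L'_k$ as $\eta$ has over
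their parts in $C_t$. Since $L_k$ and $L'_k$ converge to the same current, $\eta$
evaluated on $[L_k]-[L'_k]$ tends to zero. The integral classes form a lattice in
$H_2(C_t,E;\R)$, and the claim follows.

Since $E$ and $F$ are disjoint, there is an intersection pairing between
$H_2(C_t,E;\Z)$ and $H_2(C_t,F;\Z)$. By the claim,
\begin{equation}\label{eq:int}
[L_k]\cdot[H_k]=[L'_k]\cdot[H_k]
\end{equation}
for large $k$. The right-hand side is at most one, because $L'_k$ and $H_k$ meet
once and transversely in $M_{n_k}$. On the other hand, $L_k$ and $H_k$ restrict to
irreducible curves in $\Int C_{-3}$ by Lemma~\ref{lem:connected}(2), and these are
distinct because their intersection numbers with $A$ differ. So their intersection
points are isolated and positive, and a tangency counts at least twice. The
left-hand side of \eqref{eq:int} is therefore at least two, a contradiction.
\end{proof}

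\section{Finiteness of fillings}\label{sec:finite}

\subsection{Extending fiberwise embeddings}

For $D\subset S^2\times S^2$ and $b\in S^2$ we write
$D_b=\{x\in S^2:(x,b)\in D\}$. The topology of the slices in the following lemma
may vary with $b$ in an arbitrary way.

\begin{lemma}\label{lem:extend}
Let $D\subset S^2\times S^2$ be a compact set whose slices $D_b$ are all nonempty
and connected. Let $U$ be an open neighborhood of $D$, and let
$h\colon U\to S^2\times S^2$ be a smooth map of the form $h(x,b)=(h_b(x),b)$,
where each $h_b$ is an orientation-preserving embedding. Then some diffeomorphism
of $S^2\times S^2$ of the same form agrees with $h$ near $D$.
\end{lemma}

\begin{proof}
By a \emph{subsurface} we mean a compact connected submanifold of $S^2$ of
codimension zero, possibly $S^2$ itself. The complement of a subsurface $S$ is a
union of disks, one for each boundary circle. Hence the restriction map
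\begin{equation}\label{eq:res}
\Diff^+(S^2)\longrightarrow\Emb^+(S,S^2)
\end{equation}
is surjective. It is a fibration \cite{Palais}, and its fibers are weakly
contractible by Smale's theorem \cite{Smale}.

For each $b$ there is a subsurface $S$ with $D_b\subset\Int S$ and $S\subset U_b$,
and the same $S$ works for all nearby $b$. Triangulate the second factor so finely
that, for each vertex $v$, a single subsurface $S_v$ works for all $b$ in the
closed star of $v$. For a simplex $\sigma$, let $D_\sigma$ be the union of the
slices $D_b$ over the closed star of $\sigma$. This set is compact. It is also
connected, because the part of $D$ over the star maps onto the star by a closed
map with connected fibers. Moreover $D_\sigma\subset D_\tau$ for every face $\tau$
of $\sigma$. By induction on the dimension we can therefore choose subsurfaces
$S_\sigma$ such that
\[
D_\sigma\subset\Int S_\sigma,\qquad
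S_\sigma\subset S_\tau\quad\text{for every face $\tau$ of $\sigma$}.
\]

We now construct a continuous map $b\mapsto g_b\in\Diff^+(S^2)$ with $g_b=h_b$ on
$S_\sigma$ whenever $b\in\sigma$. Suppose that it has been defined on
$\partial\sigma$. Since $S_\sigma\subset S_\tau$ for the faces $\tau$, it is a
lift of $b\mapsto h_b|_{S_\sigma}$ through \eqref{eq:res}, with $S=S_\sigma$. The
lift extends over $\sigma$, because the fibers are nonempty and weakly
contractible.

If $(x,b)\in D$, then $x\in\Int S_\sigma$ for every simplex $\sigma$ containing
$b$. Hence $g_b(x)=h_b(x)$ on a neighborhood $U'$ of $D$. It remains to make $g$
smooth in $b$. Regard $S^2$ as the unit sphere in $\R^3$, and approximate the
family $g_b$, uniformly in the $C^1$ norm, by a smooth family
$g'_b\colon S^2\to\R^3$. Let $\chi$ be a cutoff function supported in $U'$ and
equal to $1$ near $D$. The radial projection of $\chi h_b+(1-\chi)g'_b$ to $S^2$
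is smooth in $(x,b)$, agrees with $h_b$ near $D$, and is $C^1$--close to $g_b$.
It is therefore a diffeomorphism for every $b$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

It suffices to show that every infinite sequence $W_1,W_2,\ldots$ of Liouville
fillings has two equivalent members. By Proposition~\ref{prop:mix} there are
$m\ne n$ such that $\Theta=(\pi_m,\rho_n)$ embeds $\Int C_{-1}$ in
$S^2\times S^2$. We first identify $W_n$ with $W_m$, then connect their symplectic
forms, and finally correct the primitives near the boundary.

\smallskip
\noindent\emph{The diffeomorphism.} Identify $M_n$ with $S^2\times S^2$ by
$(\pi_n,\rho_n)$. Then $\Theta$ preserves the second coordinate. It preserves the
orientations of the horizontal spheres, since these are holomorphic and $d\pi_m$
preserves complex orientations. The slices of $D=C_{-1/2}$ are nonempty and
connected by Lemma~\ref{lem:connected}(2). Hence Lemma~\ref{lem:extend} gives a
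diffeomorphism
\[
\Theta_n\colon M_n\to S^2\times S^2
\]
which equals $\Theta$ on $C_{-1/2}$ and has second component $\rho_n$. Exchanging
the roles of the factors, we get a diffeomorphism
$\Theta_m\colon M_m\to S^2\times S^2$ which equals $\Theta$ on $C_{-1/2}$ and has
first component $\pi_m$. Both $\Theta_n(W_n)$ and $\Theta_m(W_m)$ are equal to
\[
X=(S^2\times S^2)\setminus\Theta(\Int C).
\]
We use $\Theta_n$ and $\Theta_m$ to identify both fillings with $X$. The two
identifications agree on the collar $N=[-\frac12,0]\times Y$.

\smallskip
\noindent\emph{The symplectic forms.} Let $\lambda_n$ and $\lambda_m$ be the two
Liouville forms on $X$, with differentials $\omega_n$ and $\omega_m$. Let
$\sigma_1$ and $\sigma_2$ be the pullbacks of a positive area form on $S^2$ under
the two projections. They are exact on $X$, because $X$ misses
$\Theta(A\cup B)=(S^2\times\{\infty\})\cup(\{\infty\}\times S^2)$. The form
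$\omega_n$ is positive on the fibers of the second projection, and $\omega_m$ is
positive on the fibers of the first. Thus
\[
\omega_n\wedge\sigma_2>0,\qquad \sigma_1\wedge\sigma_2>0,\qquad
\omega_m\wedge\sigma_1>0 .
\]
Following Thurston \cite{ThurstonS}, we add a large multiple of a form from the
base. For $K>0$ consider the piecewise linear path of exact forms with vertices
\begin{equation}\label{eq:path}
\omega_n,\quad \omega_n+K\sigma_2,\quad \sigma_1+K\sigma_2,\quad
K\sigma_1+\sigma_2,\quad \omega_m+K\sigma_1,\quad \omega_m .
\end{equation}
Since $\sigma_1^2=\sigma_2^2=0$, the first, third and fifth segments consist of
symplectic forms for every $K$. A form on the second segment is $\eta+K\sigma_2$,
where $\eta$ is a convex combination of $\omega_n$ and $\sigma_1$. Its square is
$\eta^2+2K\,\eta\wedge\sigma_2$, which is positive for all such $\eta$ once $K$ is
large. The fourth segment is treated in the same way, and we fix a large $K$.

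On $N$ we have $\sigma_1(v,Jv)\ge0$, with equality only for $v\in\ker d\pi_m$, and
$\sigma_2(v,Jv)\ge0$, with equality only for $v\in\ker d\rho_n$. These kernels are
transverse. So every vertex of \eqref{eq:path}, and hence every form of the path,
tames $J$ on $N$.

\smallskip
\noindent\emph{The Liouville forms.} Choosing primitives of $\sigma_1$ and
$\sigma_2$, we lift \eqref{eq:path} to a path of $1$--forms $\beta_\tau$,
$\tau\in[0,1]$, from $\lambda_n$ to $\lambda_m$. Let $g(s)\ge0$ be a nondecreasing
function which vanishes near $s=-\frac12$ and equals $e^s$ near $s=0$. Extend
$\gamma=g(s)\alpha$ by zero from $N$ to $X$. Then
\[
d\gamma(v,Jv)=(g'\,ds\wedge\alpha+g\,d\alpha)(v,Jv)\ge0
\]
on $N$. Hence $d(\beta_\tau+k\gamma)$ is symplectic for every $\tau$ and every
$k\ge0$.

For $k>0$, the Liouville field of $\beta_\tau+k\gamma$ near $Y$ is that of
$e^s\alpha+\beta_\tau/k$. It converges to $\partial_s$ as $k\to\infty$, uniformly
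in $\tau$. So for some large $k_0$, the forms $\beta_\tau+k_0\gamma$ give a path of
Liouville forms from $\lambda_n+k_0\gamma$ to $\lambda_m+k_0\gamma$. Finally,
$\lambda_n+k\gamma$ and $\lambda_m+k\gamma$ are Liouville forms for all
$k\in[0,k_0]$, since they equal $(1+k)e^s\alpha$ near $Y$. Concatenating the three
paths shows that $W_n$ and $W_m$ are equivalent. \qed

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
In case~(1), the Liouville field of the given primitive is transverse to $Y$, and
by Stokes' theorem it points out of the bounded region. This primitive differs
from the radial one by an exact form, so we can make it radial far from $Y$. The
region between $Y$ and a large round sphere is then a Liouville cobordism to
$S^3$. In case~(2) we have $H^1(Y;\R)=0$, so the primitive near $Y$ extends to
$\R^4$ and we are in case~(1).

In case~(3), Oka's criterion shows that the domain is a regular sublevel set of an
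exhausting strictly plurisubharmonic function on $\C^2$, see \cite[\S3]{CE15}.
Taking a smoothed maximum with a rapidly growing convex function of $|z|^2$, we
may assume that its large level sets are round spheres. This gives a Stein
cobordism to $S^3$. In case~(4), Legendrian surgery on push-offs of the components
undoes the $(+1)$--surgery \cite{DG}, which gives a Weinstein cobordism to $S^3$.

The group of contactomorphisms acts on the finite set of equivalence classes of
fillings by changing the identification of the boundary. The stabilizer of $W$ has
finite index, and its elements extend to diffeomorphisms of $W$.
\end{proof}

\begin{remark}\label{rem:many}
The mirror of the knot $9_{46}$ has a Legendrian representative which bounds two
Lagrangian disks \cite{Ekholm}, namely its two standard ribbon disks. Their
exteriors are Liouville fillings of the contact $(+1)$--surgery \cite{CET}. They
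kill different summands of the Alexander module, so the kernels of the maps on
$\pi_1$ induced by the inclusion of the boundary are different. The connected sum
of $k$ copies of this contact manifold falls under case~(4), and it has at least
$2^k$ inequivalent fillings.
\end{remark}

\section{Infinite families in \texorpdfstring{$\CP^2$ and $\R^4$}{CP2 and R4}}\label{sec:infinite}

\subsection{Two cuspidal curves}

Let
\[
U_0=\{(p,q)\in\C^2: p^2\ne q^3\}.
\]
The action $t\cdot(p,q)=(t^3p,t^2q)$ of $\C^*$ shows that $U_0$ deformation
retracts onto the complement of a trefoil in any sphere centered at the origin. A
generic orbit of the unit circle generates the center of $\pi_1(U_0)$, and we
write
\[
\varphi\colon\pi_1(U_0)\longrightarrow\Gamma=\Z/2*\Z/3
\]
for the quotient by the center. The exceptional orbit $\{|p|=1,\ q=0\}$ maps to an
element of order three. A meridian of the curve maps to an element which generates
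the abelianization $\Z/6$ of $\Gamma$. This element is not conjugate into a free
factor, so it has infinite order.

Next consider the homogeneous polynomials $P=xz^2+y^3$ and $Q=yz$, and put
\[
\Delta=\{P^2=Q^3\}\subset\CP^2,\qquad U_1=\CP^2\setminus\Delta .
\]
On the chart $z=1$ the functions $p=x+y^3$ and $q=y$ are global coordinates, and
they identify $U_1\setminus\{z=0\}$ with $U_0$. In particular
$\pi_1(U_0)\to\pi_1(U_1)$ is surjective. The affine part of $\Delta$ is
homeomorphic to $\C$, and its only point at infinity is $[1:0:0]$. So $\Delta$ is
an irreducible sextic homeomorphic to $S^2$. By the duality
$H_k(U_1)\cong H^{4-k}(\CP^2,\Delta)$, we get $H_1(U_1;\Z)\cong\Z/6$ and
$H_k(U_1;\Z)=0$ for $k\ge2$.

As for Zariski's sextic with six cusps on a conic, $\varphi$ factors through
$\pi_1(U_1)$. Indeed, $\C^3\setminus\{P^2=Q^3\}$ is a $\C^*$--bundle over $U_1$,
and the map $(P,Q)$ from this bundle to $U_0$ sends fibers to orbits. It therefore
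induces a homomorphism $\pi_1(U_1)\to\Gamma$, which agrees with $\varphi$ on the
chart $z=1$. We denote it by $\varphi$ as well.

We treat the two cases together. Let $U$ be $U_0$ or $U_1$, and define $\psi$ on
$U$ by
\[
\psi=|p|^2+|q|^2-\log|p^2-q^3|^2
\qquad\text{or}\qquad
\psi=\log\frac{(|x|^2+|y|^2+|z|^2)^6}{|P^2-Q^3|^2},
\]
respectively. The function $\psi$ is exhausting. With $d^c\psi=-d\psi\circ i$, the
form $dd^c\psi$ is a positive multiple of the standard symplectic form of $\C^2$ or
of $\CP^2$. The critical set of $\psi$ is semialgebraic, so there are finitely many
critical values. For large $R$ the sublevel set
\[
W=\{\psi\le R\}
\]
is therefore a Stein domain and a deformation retract of $U$. Up to scale, it is
symplectically embedded in $\R^4$ or in $\CP^2$. Let $(Y,\xi)$ be its contact
boundary, and let $j\colon\pi_1(Y)\to\pi_1(W)$ be induced by the inclusion.

\begin{proposition}\label{prop:twist}
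For large $R$ there is a contactomorphism $f$ of $(Y,\xi)$ such that the normal
subgroups $\ker(j\circ f_*^n)\subset\pi_1(Y)$, $n\in\Z$, are pairwise distinct.
\end{proposition}

\begin{proof}
In the coordinates $(p,q)$ we have $\psi=\kappa-\log|G|^2$, where $G=p^2-q^3$ and
$\kappa$ is smooth and strictly plurisubharmonic on $\C^2$. Let $v$ be the vector
field generating the action of the positive reals. Then $d\psi(v)=d\kappa(v)-12$.
Fix a closed ball $\mathbb B$ centered at the origin on which this is negative.
The curve $\{G=0\}$ meets $\partial\mathbb B$ transversely in a trefoil. For large
$R$, the set $\partial\mathbb B\cap W$ is the complement of an open tubular
neighborhood of this trefoil. Its boundary torus $T$ divides $Y$ into the two
connected pieces
\[
Y_{\mathrm{in}}=Y\cap\mathbb B,\qquad Y_{\mathrm{out}}=Y\setminus\Int\mathbb B .
\]
We put the base point on $T$ and record two facts.
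\begin{enumerate}
\item[(a)] The group $\pi_1(Y_{\mathrm{in}})$ surjects onto $\pi_1(W)$. Indeed,
$\psi$ increases to infinity along the flow lines of $-v$ in $\mathbb B\cap U$, so
these flow lines give an isotopy in $U$ from $\partial\mathbb B\cap W$ to
$Y_{\mathrm{in}}$.
\item[(b)] The group $\varphi j(\pi_1(Y_{\mathrm{out}}))$ contains an element $b$
of order three. Indeed, on the line $q=0$ the function $\psi$ depends only on
$|p|$ and tends to infinity with $|p|$. So for large $R$ a circle
$\{|p|=\mathrm{const},\ q=0\}$ lies in $Y_{\mathrm{out}}$.
\end{enumerate}

We now construct a contactomorphism isotopic to the Dehn twist along $T$ in the
direction of a meridian $\mu$ of the curve. Near the trefoil, $u=p/q$ and $G$ are
holomorphic coordinates, and the trefoil is a circle $\{|u|=\mathrm{const}\}$ in
$\{G=0\}$. Let $\mathcal A$ be a closed annulus around this circle in the
$u$--plane, and put $\theta=\arg G$. The part of $Y$ lying over $\mathcal A$ in
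this chart is given by $|G|=e^{(\kappa-R)/2}$, so for large $R$ it is parametrized
by $(u,\theta)\in\mathcal A\times S^1$. As $R\to\infty$, the torus $T$ converges to
the product of the trefoil with $S^1$. The contact form
$d^c\psi=d^c\kappa-2\,d\theta$ converges in $C^\infty$ to
\[
\alpha_\infty=\beta-2\,d\theta ,
\]
where $\beta$ is the restriction of $d^c\kappa$ to the curve.

Since $d\beta$ is an area form, there are coordinates
$(r,\phi)\in I\times\R/2\pi\Z$ near the core of $\mathcal A$, with $I$ an
interval, in which $\beta=r\,d\phi+2\,dw$ for some function $w$. Setting
$\vartheta=\theta-w$, we get $\alpha_\infty=r\,d\phi-2\,d\vartheta$. Choose a
function $h(r)$ with compact support in the interior of $I$ and with
$\int h\,dr=-4\pi$. Let $k(r)$ be the primitive of $\frac12rh'(r)$ which vanishes
to the left of this support. It equals $2\pi$ to the right of the support. Then
\[
f_\infty(r,\phi,\vartheta)=\bigl(r,\ \phi+h(r),\ \vartheta+k(r)\bigr)
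\]
has compact support, preserves $\alpha_\infty$, and is isotopic to the Dehn twist
in the direction of $\mu$.

For large $R$, the straight path from $\alpha_\infty$ to $d^c\psi$ consists of
contact forms, and the vector field of Gray's theorem is as small as we like. Its
flow is then defined up to time one near the support of $f_\infty$. Conjugating
$f_\infty$ by this flow and extending by the identity gives the contactomorphism
$f$. Up to an inner automorphism, and after reversing $\mu$ if necessary, $f_*$ is
the identity on the image of $\pi_1(Y_{\mathrm{in}})$ and conjugation by $\mu$ on
the image of $\pi_1(Y_{\mathrm{out}})$.

Suppose that $jf_*^m$ and $jf_*^n$ have the same kernel. Both are surjective, so
they differ by an automorphism of $\pi_1(W)$. They agree on
$\pi_1(Y_{\mathrm{in}})$, so by (a) this automorphism is the identity. Restricting
to $\pi_1(Y_{\mathrm{out}})$ and applying $\varphi$, we find that
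$\varphi j(\mu)^{m-n}$ commutes with the element $b$ of (b). The centralizer of $b$
in $\Z/2*\Z/3$ has order three, while $\varphi j(\mu)$ has infinite order. Hence
$m=n$.
\end{proof}

\subsection{A hyperbolic boundary inside the domain}

Proposition~\ref{prop:twist} gives infinitely many fillings which differ only in
the identification of the boundary. To turn them into different manifolds we use
the following two results.

\begin{itemize}
\item \cite{Myers} Every knot in a closed oriented $3$--manifold is smoothly
concordant to a knot with hyperbolic exterior.
\item \cite[Theorem~1.1]{DR} Consider a totally real concordance, cylindrical near
its boundary, between two Legendrian knots in the symplectization of a contact
$3$--manifold. Then for some large $k$ there is a Lagrangian concordance between
the knots obtained from its two ends by $k$ positive and $k$ negative
stabilizations.
\end{itemize}

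\begin{proposition}\label{prop:collar}
For every closed connected contact $3$--manifold $(Y,\xi)$ there is a Weinstein
cobordism $Z$ from $(Y,\xi)$ to a contact manifold $(Y',\xi')$ with the following
properties.
\begin{enumerate}
\item The manifold $Y'$ is hyperbolic.
\item The inclusion $Y\subset Z$ is a homotopy equivalence, and
$\pi_1(Y')\to\pi_1(Z)$ is surjective.
\item For every Weinstein filling $W$ of $(Y,\xi)$, the domain $W\cup Z$ embeds
symplectically in $W$ after rescaling.
\end{enumerate}
\end{proposition}

\begin{proof}
Attach a Weinstein $1$--handle $h^1$ to $Y$, and let $Y^+=Y\#(S^1\times S^2)$ be
the new boundary. Let $\Lambda_+\subset Y^+$ be a Legendrian knot which meets the
belt sphere once and transversely. By Myers' theorem there is a smooth concordance
$\Sigma\subset[0,1]\times Y^+$ with upper end $\Lambda_+$ whose lower end
$\Lambda_-$ has hyperbolic exterior. We may assume that $\Lambda_-$ is Legendrian
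and that $\Sigma$ is cylindrical near its boundary. Then $\Sigma$ is totally real
near its boundary for a cylindrical almost complex structure.

Let $e$ be the normal Euler number of $\Sigma$ relative to the contact framings.
Let $c$ be the first Chern number of the symplectization on $\Sigma$, relative to
the trivialization given by $\partial_s$ and the tangent vectors of $\Lambda_\pm$.
Since $\chi(\Sigma)=0$, the algebraic numbers of positive and of negative complex
points of $\Sigma$ are $(e\pm c)/2$. These are the only obstructions to deforming
the tangent planes of $\Sigma$ into totally real planes relative to the boundary.
So if $e=c=0$, Gromov's $h$--principle for totally real embeddings
\cite[27.4.1]{CEM} makes $\Sigma$ totally real, keeping it fixed near the boundary.

A stabilization of one end changes $e$ by $\pm1$, with opposite signs for the two
ends. It changes $c$ by $\pm1$, with either sign available at either end. Since
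$e\equiv c\pmod2$, we can achieve $e=c=0$ by stabilizing. We can then stabilize
both ends simultaneously, as often as we wish, while keeping $e=c=0$. By
Thurston's Dehn surgery theorem \cite{ThurstonH}, we may thus assume that every
integral surgery on $\Lambda_-$ with framing below the contact framing is
hyperbolic. We now apply the theorem of Dimitroglou Rizell. After further
stabilizations it gives a Lagrangian concordance $L$ with lower end $\Lambda_-$
and upper end $\Lambda_+$. Stabilizations are local, so $\Lambda_+$ is still
Legendrian isotopic to a knot which meets the belt sphere once and transversely.

Let $Z$ consist of $h^1$ and a Weinstein $2$--handle attached along $\Lambda_-$.
Property~(1) holds by construction. A $2$--handle along $\Lambda_+$ would cancel
$h^1$, and $\Lambda_-$ is homotopic to $\Lambda_+$. Hence $Y\subset Z$ is a
homotopy equivalence. Also, $Z$ is obtained from $Y'$ by attaching a $2$--handle
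and a $3$--handle. This proves~(2).

For (3), let $W^\sharp$ be obtained from $W\cup h^1$ by adding the piece of the
symplectization of $Y^+$ which contains $L$, and then a Weinstein $2$--handle along
$\Lambda_+$. The two handles cancel \cite[Proposition~12.22]{CE}, so $W^\sharp$
and $W$ have symplectomorphic completions. Using the negative Liouville flow, we
see that $W^\sharp$ embeds symplectically in $W$ after rescaling.

The union of $L$ and the core of the $2$--handle is a Lagrangian disk in
$W^\sharp$. It meets $W\cup h^1$ exactly along its boundary $\Lambda_-$, near
which it is cylindrical. The core of the $2$--handle of $W\cup Z$ is a disk with
the same properties. By the Lagrangian neighborhood theorem, the identity of
$W\cup h^1$ extends to a symplectic embedding, into $W^\sharp$, of a neighborhood
of the union of $W\cup h^1$ with this core. The negative Liouville flow compresses
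all of $W\cup Z$ into this neighborhood, which proves~(3).
\end{proof}

\begin{remark}\label{rem:ball}
For $W=B^4$, Proposition~\ref{prop:collar} gives a contractible Weinstein domain
in $\R^4$ with hyperbolic boundary. So case~(2) of Corollary~\ref{cor:finite}
covers manifolds other than $S^3$; compare \cite[Question~1.5]{MT}.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:infinite}}

Let $W$, $(Y,\xi)$ and $f$ be as in Proposition~\ref{prop:twist}, with $U=U_1$ for
part~(1) and $U=U_0$ for part~(2). Let $Z$ and $(Y',\xi')$ be given by
Proposition~\ref{prop:collar}, and put
\[
W_n=W\cup_{f^n}Z,\qquad n\in\Z .
\]
Each $W_n$ is a Weinstein filling of the hyperbolic contact manifold $(Y',\xi')$.
Apply Proposition~\ref{prop:collar} to $W$ with its boundary identified by $f^n$.
It shows that $W_n$ is homotopy equivalent to $U$ and that, after rescaling, $W_n$
embeds symplectically in $W$, and hence in $\CP^2$ or in $\R^4$. In part~(1) each
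$W_n$ is thus a rational homology ball with first homology $\Z/6$, and $Y'$ is a
rational homology sphere. In part~(2) each $W_n$ is a homology circle, and so
$H_1(Y';\Z)\cong\Z$.

Let $N_n$ be the kernel of $\pi_1(Y')\to\pi_1(W_n)$. It is the preimage of
$\ker(j\circ f_*^n)$ under the surjection
\[
\pi_1(Y')\longrightarrow\pi_1(Z)\cong\pi_1(Y).
\]
By Proposition~\ref{prop:twist} the subgroups $N_n$ are pairwise distinct. A
homeomorphism $W_m\to W_n$ restricts to a homeomorphism of $Y'$, and the induced
outer automorphism of $\pi_1(Y')$ carries $N_m$ to $N_n$. By Mostow rigidity,
$\pi_1(Y')$ has only finitely many outer automorphisms. Hence each $W_m$ is
homeomorphic to $W_n$ for only finitely many $n$, and the family contains
infinitely many homeomorphism types. \qed

\begin{thebibliography}{99}

\bibitem{AS} M.~Abouzaid and P.~Seidel, \emph{An open string analogue of Viterbo
functoriality}, Geom. Topol. \textbf{14} (2010), 627--718.

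\bibitem{AAPY} S.~Akbulut, A.~Akhmedov, B.~D.~Park and E.~Z.~Yildiz,
\emph{Contractible fillings, exotic embeddings of homology three-spheres, and
braided surface bundles}, arXiv:2612.17198.

\bibitem{AR} S.~Akbulut and D.~Ruberman, \emph{Absolutely exotic compact
$4$--manifolds}, Comment. Math. Helv. \textbf{91} (2016), 1--19.

\bibitem{ADK} D.~Auroux, S.~K.~Donaldson and L.~Katzarkov, \emph{Luttinger surgery
along Lagrangian tori and non-isotopy for singular symplectic plane curves},
Math. Ann. \textbf{326} (2003), 185--203.

\bibitem{Baykur} R.~\.I.~Baykur, \emph{Planar contact $3$--manifolds with
infinitely many Stein fillings}, arXiv:2607.21303.

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and
back}, Amer. Math. Soc. Colloq. Publ. \textbf{59}, 2012.

\bibitem{CE15} K.~Cieliebak and Y.~Eliashberg, \emph{The topology of rationally
and polynomially convex domains}, Invent. Math. \textbf{199} (2015), 215--238.

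\bibitem{CEM} K.~Cieliebak, Y.~Eliashberg and N.~Mishachev, \emph{Introduction to
the $h$--principle}, second edition, Amer. Math. Soc., 2024.

\bibitem{CET} J.~Conway, J.~B.~Etnyre and B.~Tosun, \emph{Symplectic fillings,
contact surgeries, and Lagrangian disks}, Int. Math. Res. Not. (2021), 6020--6050.

\bibitem{DR} G.~Dimitroglou Rizell, \emph{Lagrangian approximation of totally real
concordances}, arXiv:2408.16614.

\bibitem{DRG} G.~Dimitroglou Rizell and R.~Golovko, \emph{Instability of
Legendrian knottedness, and non-regular Lagrangian concordances of knots},
preprint, 2024.

\bibitem{DG} F.~Ding and H.~Geiges, \emph{Symplectic fillability of tight contact
structures on torus bundles}, Algebr. Geom. Topol. \textbf{1} (2001), 153--172.

\bibitem{Ekholm} T.~Ekholm, \emph{Non-loose Legendrian spheres with trivial
contact homology DGA}, J. Topol. \textbf{9} (2016), 826--848.

\bibitem{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic
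manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{Kaloti} A.~Kaloti, \emph{Stein fillings of planar open books},
arXiv:1311.0208.

\bibitem{LMY} T.-J.~Li, C.~Y.~Mak and K.~Yasui, \emph{Calabi--Yau caps, uniruled
caps and symplectic fillings}, Proc. Lond. Math. Soc. \textbf{114} (2017),
159--187.

\bibitem{Lisca} P.~Lisca, \emph{On symplectic fillings of lens spaces}, Trans.
Amer. Math. Soc. \textbf{360} (2008), 765--799.

\bibitem{LW} S.~Lisi and C.~Wendl, \emph{Spine removal surgery and the geography
of symplectic fillings}, arXiv:1902.01326.

\bibitem{MT} T.~E.~Mark and B.~Tosun, \emph{On contact type hypersurfaces in
$4$--space}, Invent. Math. \textbf{228} (2022), 493--534.

\bibitem{McDuff} D.~McDuff, \emph{The structure of rational and ruled symplectic
$4$--manifolds}, J. Amer. Math. Soc. \textbf{3} (1990), 679--712.

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$--holomorphic curves and
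symplectic topology}, second edition, Amer. Math. Soc. Colloq. Publ. \textbf{52},
2012.

\bibitem{Myers} R.~Myers, \emph{Homology cobordisms, link concordances, and
hyperbolic $3$--manifolds}, Trans. Amer. Math. Soc. \textbf{278} (1983), 271--288.

\bibitem{Oz1} B.~Ozbagci, \emph{Contact $3$--manifolds with infinitely many
rational homology ball Stein fillings}, arXiv:2610.34381.

\bibitem{Oz2} B.~Ozbagci, \emph{Legendrian surgery on the unit cotangent bundle of
the Klein bottle and infinitely many Stein fillings}, arXiv:2611.19217.

\bibitem{OS} B.~Ozbagci and A.~I.~Stipsicz, \emph{Contact $3$--manifolds with
infinitely many Stein fillings}, Proc. Amer. Math. Soc. \textbf{132} (2004),
1549--1558.

\bibitem{Palais} R.~S.~Palais, \emph{Local triviality of the restriction map for
embeddings}, Comment. Math. Helv. \textbf{34} (1960), 305--312.

\bibitem{Shev} V.~V.~Shevchishin, \emph{Lagrangian embeddings of the Klein bottle
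and combinatorial properties of mapping class groups}, Izv. Math. \textbf{73}
(2009), 797--859.

\bibitem{Smale} S.~Smale, \emph{Diffeomorphisms of the $2$--sphere}, Proc. Amer.
Math. Soc. \textbf{10} (1959), 621--626.

\bibitem{Taubes} C.~H.~Taubes, \emph{The structure of pseudo-holomorphic
subvarieties for a degenerate almost complex structure and symplectic form on
$S^1\times B^3$}, Geom. Topol. \textbf{2} (1998), 221--332.

\bibitem{ThurstonS} W.~P.~Thurston, \emph{Some simple examples of symplectic
manifolds}, Proc. Amer. Math. Soc. \textbf{55} (1976), 467--468.

\bibitem{ThurstonH} W.~P.~Thurston, \emph{The geometry and topology of
three-manifolds}, lecture notes, Princeton University, 1979.

\bibitem{Wendl} C.~Wendl, \emph{Strongly fillable contact manifolds and
$J$--holomorphic foliations}, Duke Math. J. \textbf{151} (2010), 337--384.

\end{thebibliography}

\end{document}
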